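\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{corollary}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Level-2 large deviation principle for Sinai billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the billiard outside a periodic array of discs of radius $r$ in the plane, with finite or infinite horizon. For all $r$ outside a set of Hausdorff dimension zero, we prove the full level-2 Large Deviation Principle for the collision map, both under the Liouville measure and for weighted periodic orbits. The rate function is the Lyapunov exponent minus the entropy. The itineraries are cut out of a countable Markov shift by infinitely many inequalities, and no Gibbs property is available. We replace it by a subexponential bound on the approach of invariant measures to the singularities. For every $r$, we obtain a weighted equidistribution of periodic orbits to the Liouville measure.
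\end{abstract}
\maketitle

\section{Introduction}

For uniformly hyperbolic maps, the probability that an orbit imitates a given invariant measure decays at an exponential rate equal to the sum of the positive Lyapunov exponents minus the entropy \cite{Kif90,You90}. The proof rests on two facts. Admissible words can be joined freely, and the measure of a cylinder is comparable to the reciprocal of the unstable Jacobian, which is the Gibbs property. Takahasi \cite{Tak} dispensed with the Gibbs property on the countable full shift, with a view to systems coded by such shifts, and deduced a weighted equidistribution of periodic points. For more general countable Markov shifts, see the level-2 upper bounds in \cite{IRV26} and the level-1 results in \cite{IJV26}. For smooth interval maps without hyperbolicity, see \cite{CRT19}. This paper treats Sinai billiards, where neither of the two facts is available.

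For a metrizable space $Y$, write $\mathcal M(Y)$ for the Borel probability measures on $Y$ with the weak topology. Probability measures $\tilde\mu_n$ on a metrizable space satisfy the \emph{Large Deviation Principle} (LDP) with a lower semicontinuous \emph{rate function} $I$ if
\[
\liminf_{n\to\infty}\frac1n\log\tilde\mu_n(\mathcal G)\ge-\inf_{\mathcal G}I,\qquad
\limsup_{n\to\infty}\frac1n\log\tilde\mu_n(\mathcal C)\le-\inf_{\mathcal C}I
\]
for all open $\mathcal G$ and all closed $\mathcal C$. The rate function is \emph{good} if its sublevel sets are compact. Given a map $T$, put
\[
V_n(x)=\frac1n\sum_{j=0}^{n-1}\delta_{T^jx},\qquad S_nf=\sum_{j=0}^{n-1}f\circ T^j.
\]
An LDP for the distributions of $V_n$ is called \emph{level-2}, and one for those of $S_nf/n$ is called \emph{level-1}.

Sinai billiards are modeled by towers over countable full shifts \cite{You98,Che99}. With these, Rey-Bellet and Young \cite{RY08} and Melbourne and Nicol \cite{MN08} proved a level-1 LDP for H\"older observables in a small neighborhood of the mean. Demers and Zhang \cite{DZ11} obtained local results by transfer operators. These methods perturb a spectral gap and do not reach deviations of arbitrary size. Equilibrium states for finite horizon were studied in \cite{BD20,BD22}, and invariant measures satisfying an integrability condition at the singularities were coded in \cite{LM18}. That condition can fail \cite{CDLZ24}. To our knowledge, a full LDP was not known for any Sinai billiard, even at level 1.

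The main difficulty is the lower bound. A beam of trajectories with a given itinerary is trimmed by the discs which it narrowly misses. Its measure can therefore be far smaller than the Jacobian predicts, and it may be too thin to be joined to another beam. An invariant measure along which this happens at all scales might be invisible to the Liouville measure. Since the rate function involves every invariant measure, such measures must be ruled out.

Our strategy separates two cases. A measure of positive entropy has orbits on both sides of its typical orbit, and they keep that orbit away from the obstacles. For measures of zero entropy we vary the radius. The key observation is that \emph{every} sequence of discs carries a formal trajectory which is analytic in $r$ all the way down to $r=0$. Consequently a given itinerary comes close to a tangency for very few radii, and there are very few itineraries of low complexity.

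The limit $r\to0$ is the anti-integrable limit, used for small scatterers in \cite{Chen04}. We also use a zero-one law of Tanny \cite{Tan74} and a version of Katok's construction of horseshoes \cite{Kat80}. For piecewise monotonic interval maps, an approximation of measures of positive entropy by periodic orbits is given in \cite{Taz23}.

\subsection{Statements of results}
Let $\mathcal Z\subset\mathbb R^2$ be a finite union of cosets of a lattice $\mathcal L$, and let $2r_*$ be the least distance between its points. For $0<r<r_*$, place a disc of radius $r$ at each point of $\mathcal Z$. We make no assumption on the horizon.

Let $M$ be the compact space of outgoing unit vectors on the boundaries of the discs, modulo $\mathcal L$. It has coordinates $(\theta,\varphi)$, where $\theta$ is the direction of the outward normal and $\varphi\in[-\pi/2,\pi/2]$ is the angle from the normal to the vector. The collision map $T$ preserves the \emph{Liouville measure} $m$, the probability measure proportional to $\cos\varphi\,d\theta\,d\varphi$. A point is \emph{regular} if its whole trajectory is defined and is nowhere tangent to a disc. Almost every point is regular.

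Let $J^u>1$ be the factor by which $T$ expands unstable wave fronts; see \eqref{Phi}. For an invariant measure $\mu$ carried by regular points, let $h(\mu)$ be its entropy and $\lambda(\mu)=\int\log J^u\,d\mu\in(0,\infty]$ its Lyapunov exponent. Define $I\colon\mathcal M(M)\to[0,\infty]$ by
\[
I(\mu)=\lambda(\mu)-h(\mu)
\]
if $\mu$ is such a measure and $\lambda(\mu)<\infty$, and by $I(\mu)=\infty$ otherwise.

Let $E_n$ be the set of regular points with $T^nx=x$. For $x\in E_n$, let $\Lambda_n(x)$ be the modulus of the unstable eigenvalue of $DT^n(x)$. We consider two sequences of measures on $\mathcal M(M)$:
\[
\tilde m_n=m\circ V_n^{-1},\qquad
\tilde\mu_n=\frac1{Z_n}\sum_{x\in E_n}\frac{\delta_{V_n(x)}}{\Lambda_n(x)},\qquad
Z_n=\sum_{x\in E_n}\frac1{\Lambda_n(x)}.
\]
We will see that $0<Z_n<\infty$ for large $n$.

\begin{theorema}[the level-2 LDP]
There is a set $\mathcal E\subset(0,r_*)$ of Hausdorff dimension zero such that for every $r\in(0,r_*)\setminus\mathcal E$, both $\{\tilde m_n\}$ and $\{\tilde\mu_n\}$ satisfy the LDP with the good rate function $I$.
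\end{theorema}

Much of the proof holds for all radii. The upper bound holds for every $r$ on the space of itineraries, and the lower bound matches it at every measure whose ergodic components have positive entropy. This is enough for the next result.

\begin{theoremb}[level-2 weighted equidistribution]
Let $r\in(0,r_*)$ be arbitrary. Then $(1/n)\log Z_n\to0$, and for every neighborhood $\mathcal G$ of $m$, the sequence $\tilde\mu_n(\mathcal M(M)\setminus\mathcal G)$ decays exponentially. In particular, for every continuous $f\colon M\to\mathbb R$,
\[
\lim_{n\to\infty}\frac1{Z_n}\sum_{x\in E_n}\frac{f(x)}{\Lambda_n(x)}=\int f\,dm.
\]
\end{theoremb}

These are the weights used in periodic orbit computations for the Lorentz gas \cite{CGS92}.

\subsection{Applications}
The theorems cover a single disc on the square torus, where the horizon is always infinite, and the Lorentz gas on the triangular lattice. We say that the horizon is \emph{finite} if every line meets the interior of a disc.

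\begin{corollary}
Let $r\notin\mathcal E$, and let the initial condition be distributed according to $m$.
\begin{itemize}
\item[(a)] For every continuous $f\colon M\to\mathbb R$, the averages $S_nf/n$ satisfy the LDP on $\mathbb R$ with the rate function $t\mapsto\inf\{I(\mu)\colon\int f\,d\mu=t\}$. Moreover,
\[
\lim_{n\to\infty}\frac1n\log\int e^{S_nf}dm=\sup_\mu\Big(\int f\,d\mu-I(\mu)\Big).
\]
\item[(b)] If the horizon is finite, then the displacement of the particle in the plane after $n$ collisions, divided by $n$, satisfies the LDP on $\mathbb R^2$.
\end{itemize}
\end{corollary}

\subsection{Structure of the paper}
Section~2 represents the billiard inside a countable Markov shift. Section~3 controls the approach of invariant measures to the singularities. Section~4 proves the lower and upper bounds and the theorems, and ends with some open questions.

Throughout we fix $0<r_0<r_1<r_*$, assume $r\in[r_0,r_1]$ unless stated otherwise, and put
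\[
\rho=r_1/r_*<1,\qquad \tau_*=2(r_*-r_1).
\]
Positive constants $C,c$, and those implied by $\asymp$, depend only on $\mathcal Z$, $\mathcal L$, $r_0$ and $r_1$.

\section{Symbolic representation}

\subsection{Formal trajectories}
Let $\mathbb A$ be the countable set of ordered pairs of distinct points of $\mathcal Z$, modulo $\mathcal L$. Let $X\subset\mathbb A^{\mathbb Z}$ consist of the sequences of the form $x_j=(o_j,o_{j+1})$ with $o_j\in\mathcal Z$. It is a countable Markov shift, and $\sigma$ denotes the left shift. Put $e_j=o_{j+1}-o_j$ and $\ell_j=|e_j|$. Let $\psi_j\in(-\pi,\pi]$ be the oriented angle from $-e_{j-1}$ to $e_j$. We consider the following equations for real unknowns $\varphi_j$:
\begin{equation}\label{eq}
2\varphi_j=\psi_j+\eta_{j-1}-\eta_j,\qquad
\eta_j=\arcsin\frac{r(\sin\varphi_{j+1}-\sin\varphi_j)}{\ell_j}.
\end{equation}

\begin{lemma}\label{contraction}
Let $x\in X$.
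\begin{itemize}
\item[(a)] Let $r\in[0,r_1]$ and $-\infty\le a<b\le\infty$. If real values are prescribed at the finite endpoints, then the equations \eqref{eq} for $a<j<b$ have a unique solution, which depends smoothly on these values. The difference of two solutions satisfies
\[
|\Delta\varphi_j|\le\max\{\rho^{j-a}|\Delta\varphi_a|,\ \rho^{b-j}|\Delta\varphi_b|\},
\]
where the term of an infinite endpoint is omitted.
\item[(b)] There are $\varepsilon>0$, $\rho'<1$ and a bounded convex complex neighborhood $\mathcal D$ of $[0,r_1]$, all independent of $x$, with the following properties. For $r\in\mathcal D$ and $\varphi_j,\varphi_{j+1}$ in the strip $|\operatorname{Im}|\le\varepsilon$, the function $\eta_j$ is holomorphic, bounded by $C/\ell_j$, and $\rho'$-Lipschitz in $(\varphi_j,\varphi_{j+1})$ for the maximum norm. The solution on $\mathbb Z$ extends holomorphically to $r\in\mathcal D$, with values in that strip and bounded by $C$.
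\end{itemize}
\end{lemma}

\begin{proof}
Put $A=r(\sin\varphi_{j+1}-\sin\varphi_j)$ and $B=r(|\cos\varphi_j|+|\cos\varphi_{j+1}|)$. The vector $(A,B)$ is a sum of two vectors of length $r$, so $A^2+B^2\le4r^2$. Hence
\begin{equation}\label{lip}
\Big|\frac{\partial\eta_j}{\partial\varphi_j}\Big|+\Big|\frac{\partial\eta_j}{\partial\varphi_{j+1}}\Big|
=\frac{B}{\sqrt{\ell_j^2-A^2}}\le\sqrt{\frac{4r^2-A^2}{\ell_j^2-A^2}}\le\frac{2r}{\ell_j}\le\rho.
\end{equation}
Thus \eqref{eq} is the fixed point equation of a smooth $\rho$-contraction of the space of bounded sequences. Two solutions satisfy $|\Delta\varphi_j|\le\rho\max|\Delta\varphi_{j\pm1}|$ for $a<j<b$, and (a) follows.

The variables $\varphi_j,\varphi_{j+1}$ modulo $2\pi$, $r$ and $1/\ell_j$ range in a compact set. So \eqref{lip} persists, with some $\rho'<1$, in a uniform complex neighborhood. There $|\operatorname{Im}\eta_j|\le\rho'\varepsilon+C|\operatorname{Im}r|\le\varepsilon$ if $\mathcal D$ is thin enough. The contraction therefore preserves the strip, and its fixed point is a uniform limit of holomorphic functions of $r$.
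\end{proof}

We write $\varphi_j(x)$ for the solution on $\mathbb Z$. For real $r$ it satisfies $|\varphi_j|<\pi$.

Given any real solution, let $v_j$ be the unit vector $e_j/\ell_j$ rotated through $-\eta_j$. Let $\perp$ denote rotation through $\pi/2$. Put
\[
b_j=r\sin\varphi_j,\qquad k_j=r\cos\varphi_j,\qquad L_j=\ell_j\cos\eta_j,
\]
so that $e_j=L_jv_j+(b_{j+1}-b_j)v_j^\perp$. The \emph{$j$-th flight} is the segment
\[
\text{from }\ q_j=o_j+k_jv_j-b_jv_j^\perp\quad\text{to }\ o_{j+1}-k_{j+1}v_j-b_{j+1}v_j^\perp .
\]
It joins the two circles and has direction $v_j$ and length
\[
\tau_j=L_j-k_j-k_{j+1}\ge\ell_j-2r\ge\tau_*.
\]
The signed distance of $o\in\mathbb R^2$ from its line, positive on the left, is
\begin{equation}\label{dist}
d_j(o)=b_j+\det(v_j,o-o_j).
\end{equation}
By \eqref{eq}, $v_j$ is $v_{j-1}$ rotated through $\pi+2\varphi_j$. Hence consecutive flights share an endpoint and obey the law of reflection there.

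A formal trajectory may cross other discs, or reflect from the inner side of a circle. To measure how far it is from doing so, define the \emph{clearances}
\begin{align*}
g_*(x)&=\operatorname{dist}\big(\text{$0$-th flight},\ \mathcal Z\setminus\{o_0,o_1\}\big)-r,\\
g(x)&=\min\{g_*(x),\ \pi/2-|\varphi_0|,\ \pi/2-|\varphi_1|\}.
\end{align*}
The endpoints of a flight are Lipschitz functions of its two angles, uniformly in the letter. By Lemma~\ref{contraction}(a) there is therefore $C_0$ such that
\begin{equation}\label{holder}
\begin{gathered}
\text{if $x_i=y_i$ for $|i|\le n$, then each of $\varphi_0,\varphi_1,\tau_0,g_*,g$}\\
\text{differs at $x$ and $y$ by at most $C_0\rho^n$.}
\end{gathered}
\end{equation}
Set
\[
X_r=\{x\colon g(\sigma^jx)\ge0\text{ for all }j\},\qquad X_r^\circ=\{x\colon g(\sigma^jx)>0\text{ for all }j\}.
\]
The set $X_r$ is closed, and $\Pi(x)=(q_0,v_0)$ defines a continuous map $\Pi\colon X_r\to M$. We call $x\in X_r$ \emph{proper} if $k_j>0$ for all $j$.

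It is convenient to put
\[
u_j=\pi/2-\varphi_j,\qquad s_j=1-\cos u_j,\qquad \chi_j=\pi-\psi_j.
\]
Then \eqref{eq} reads
\begin{equation}\label{equ}
\chi_j=2u_j+\arcsin\frac{r(s_{j+1}-s_j)}{\ell_j}+\arcsin\frac{r(s_{j-1}-s_j)}{\ell_{j-1}}.
\end{equation}
If $0\le u_j\le\pi$, then each arcsine is at least $-\arcsin(\sin^2(u_j/2))\ge-u_j/2$. So the right side of \eqref{equ} is at least $u_j$.

\begin{lemma}\label{coding}
Every billiard trajectory without tangential collisions solves \eqref{eq}. The map $\Pi$ is injective on proper sequences, and it conjugates $\sigma|_{X_r^\circ}$ to $T$ on the regular points.
\end{lemma}

\begin{proof}
For a billiard trajectory, the angle from $v_j$ to $e_j$ is $\eta_j$. The law of reflection gives $2\varphi_j+\eta_j-\eta_{j-1}\equiv\psi_j$ modulo $2\pi$. By the inequality just noted, the left side is at most $\pi-u_j<\pi$. By mirror symmetry it exceeds $-\pi$. Hence it equals $\psi_j$.

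Conversely, the flights of a proper sequence form a billiard trajectory which passes straight through any tangency. The discs which it hits are determined by $(q_0,v_0)$. It is regular exactly when $x\in X_r^\circ$.
\end{proof}

\subsection{Jacobi fields and the Liouville measure}
Consider a smooth family of solutions with fixed $r$ and all $k_j>0$, and denote the derivative by a dot. Put
\[
\xi_j=(-1)^jk_j(\dot\varphi_j+\dot\eta_j),\qquad\omega_j=(-1)^j\dot\eta_j .
\]
The identities $L_j\dot\eta_j=k_{j+1}\dot\varphi_{j+1}-k_j\dot\varphi_j$ and $2\dot\varphi_j=\dot\eta_{j-1}-\dot\eta_j$ give the Jacobi equations
\begin{equation}\label{jacobi}
\xi_{j+1}=\xi_j+\tau_j\omega_j,\qquad \omega_j=\omega_{j-1}+2\xi_j/k_j,
\end{equation}
and also
\begin{equation}\label{end}
(-1)^{j-1}k_j\dot\varphi_j=\xi_j+k_j\omega_{j-1}.
\end{equation}
At a right endpoint we define $\xi_j$ by \eqref{jacobi}. If the orthogonal projection of $o$ onto the line of the $j$-th flight is $q_j+sv_j$, then \eqref{dist} gives
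\begin{equation}\label{ddot}
\dot d_j(o)=(-1)^j(\xi_j+s\omega_j).
\end{equation}

The ratios $B_j=\omega_{j-1}/\xi_j$ and $R_j=\omega_j/\xi_j$ satisfy
\[
R_j=B_j+2/k_j,\qquad B_{j+1}=(\tau_j+1/R_j)^{-1}.
\]
For $x\in X_r$, this recursion is a uniform contraction of $[0,1/\tau_*]$, also when $k_j=0$. So it has a unique solution $B_j(x)$ in that interval, continuous in $x$. Define
\begin{equation}\label{Phi}
\Phi(x)=-\log(1+\tau_0R_0(x))\in[-\infty,0).
\end{equation}
On $X_r^\circ$ this is the usual formula for $-\log J^u\circ\Pi$ \cite[Chapters~3 and~4]{CM06}. In particular $e^{S_n\Phi}=1/\Lambda_n$ at periodic points. The function $e^\Phi$ is continuous on $X_r$, and
\begin{equation}\label{size}
e^{\Phi}\asymp\cos\varphi_0/\ell_0 .
\end{equation}

For $n$ consecutive flights with $k_j>0$, put $J_n=\xi_n/\xi_0$, where \eqref{jacobi} is solved with some $R_0\in[1/k_0,\,2/k_0+1/\tau_*]$.

\begin{lemma}\label{volume}
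\begin{itemize}
\item[(a)] The choice of $R_0$ changes $J_n$ by a bounded factor, so that $J_n\asymp e^{-S_n\Phi}$ on proper sequences. For two sets of $n$ flights,
\[
|\log(J_n/J_n')|\le C+\sum_{j<n}\big(|\log(\tau_j/\tau_j')|+|\log(k_j/k_j')|\big).
\]
\item[(b)] The points of $M$ whose first $n$ flights have given letters and no tangency are parametrized by those boundary values $(\varphi_0,\varphi_n)$ for which all $n$ flights have positive clearance. In these coordinates,
\[
dm\asymp J_n^{-1}\cos\varphi_n\,d\varphi_0\,d\varphi_n .
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{jacobi}, $J_n$ is a polynomial in $R_0$, the $\tau_j$ and the $1/k_j$ with $j>0$. It has nonnegative coefficients and degree at most one in each variable. This gives (a).

The parametrization in (b) follows from Lemmas~\ref{contraction} and~\ref{coding}. Since $\theta=\text{const}-\eta_0-\varphi_0$, the density is a constant times $k_0|\dot\eta_0/\dot\varphi_n|$, computed for a variation with $\dot\varphi_0=0$. For this variation $\xi_0=k_0\omega_0$, that is, $R_0=1/k_0$. By \eqref{end}, $k_n|\dot\varphi_n|=|\xi_n|(1+k_nB_n)\asymp|\xi_n|$. So the density is comparable to $k_n\xi_0/\xi_n$.
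\end{proof}

\subsection{Long flights}
The next lemma is needed only when the horizon is infinite. Parts (a) and (b) are the familiar description of corridors, in a form uniform in $r$.

\begin{lemma}\label{long}
There are $K>0$ and a set $\mathbb A'\subset\mathbb A$, containing at most $C$ letters with length in any given unit interval, with the following properties. Let $x\in X_r$.
\begin{itemize}
\item[(a)] If $k_0>0$, then $x_0\in\mathbb A'$ and $\cos\varphi_0\le C\ell_0^{-1/2}$.
\item[(b)] If $k_0>0$ and $\ell_0>K$, then $\sin\varphi_0$ and $\sin\varphi_1$ have opposite signs and absolute values at least $1/2$.
\item[(c)] Let $x$ be proper. Then $\chi_j>0$ for all $j$. If $\ell_j>K$, then $\chi_j,\chi_{j+1}\ge c/\ell_j$. If $\ell_{j-1},\ell_j\le K$, then $\chi_j\ge c$.
\end{itemize}
\end{lemma}

\begin{proof}
We put all letters of length at most $K$ into $\mathbb A'$, and assume $\ell_0>K$ with $K$ large. By Minkowski's theorem there is $a\in\mathcal L\setminus\{0\}$ such that $|a|\le C$, $\langle v_0,a\rangle\ge0$, and $\delta=\det(v_0,a)$ satisfies $|\delta|\le r_0/2$. Since $|a|\ge2r_*$, we have $\langle v_0,a\rangle>r_*$.

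Any point of $\mathcal Z\setminus\{o_0,o_1\}$ which projects onto the flight has $|d_0|\ge r$. Applied to $o_0+a$ and $o_1-a$, this gives $|b_0+\delta|\ge r$ and $|b_1-\delta|\ge r$. Since $|b_0|<r$, we have $\delta\ne0$. By symmetry assume $\delta>0$. Then
\[
b_0\ge r-\delta,\qquad b_1\le-r+\delta,
\]
which proves (b).

Choose $o\in\mathcal Z$ within bounded distance of $o_0$ which projects onto the interior of the flight and has $d_0(o)\le-r$. The points $o+ia$, $0\le i\le c\ell_0$, also project onto the flight. Their signed distances increase in steps of $\delta\le r/2$ and never enter $(-r,r)$. Hence $\delta\le C/\ell_0$. It follows that $1-\sin\varphi_0\le C/\ell_0$ and $|\det(e_0,a)|\le C$. Thus $e_0$ lies within bounded distance of one of finitely many lines, and (a) follows.

In (c) we have $\chi_j\ge u_j>0$. This implies the last assertion, because there are finitely many pairs of letters of length at most $K$. Let $\ell_j>K$. If $\sin\varphi_j\le-1/2$, then $\chi_j\ge u_j\ge1$. Otherwise (b) gives $s_{j+1}-s_j\ge1$. Then the first arcsine in \eqref{equ} is at least $r/\ell_j$ and the second is at least $-u_j/2$, so $\chi_j\ge r/\ell_j$. The bound for $\chi_{j+1}$ is symmetric.
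\end{proof}

\section{Approach to the singularities}

For a $\sigma$-invariant $\nu\in\mathcal M(X_r)$, put $\lambda(\nu)=-\int\Phi\,d\nu$. By \eqref{size}, $\lambda(\nu)$ is finite exactly when $\log\ell_0$ and $\log\cos\varphi_0$ are integrable. In that case almost every sequence is proper. Since $\sum_{e\in\mathbb A}|e|^{-3}<\infty$, the partition by the letter $x_0$ then has finite entropy.

We call an ergodic $\nu$ with $\lambda(\nu)<\infty$ \emph{tempered} if almost every $x$ lies in $X_r^\circ$ and satisfies
\[
\log g(\sigma^jx)=o(|j|)\qquad(j\to\pm\infty).
\]
This holds automatically for the terms $\pi/2-|\varphi_j|$ in $g$, by integrability. Only $g_*$ is in question. The aim of this section is the following result.

\begin{prop}\label{tempered}
\begin{itemize}
\item[(a)] For every $r$, each ergodic $\nu$ on $X_r$ with $\lambda(\nu)<\infty$ and $h(\nu)>0$ is tempered.
\item[(b)] Let $\mathcal E$ be the set of $r\in(0,r_*)$ for which some ergodic $\nu$ on $X_r$ with $\lambda(\nu)<\infty$ is not tempered. Then $\mathcal E$ has Hausdorff dimension zero.
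\end{itemize}
\end{prop}

\subsection{A zero-one law}
The following is a two-sided form of Tanny's theorem \cite{Tan74}. We apply it to $f=\log^+(1/g_*)$, with $S=\sigma$ or $S=\sigma^{-1}$.

\begin{lemma}\label{tanny}
Let $S$ be an invertible ergodic transformation of a probability space, and let $f$ be measurable with values in $[0,\infty]$. If $\limsup_{n\to\infty}f(S^nx)/n<\infty$ with positive probability, then almost surely $f$ is finite and $f(S^nx)/|n|\to0$ as $n\to\pm\infty$.
\end{lemma}

\begin{proof}
By ergodicity $f$ is almost surely finite and the limit superior is less than some constant $A$. The function $f^*=\sup_{n\ge0}(f\circ S^n-An)$ is finite, dominates $f$, and satisfies $f^*\circ S-f^*\le A$. By Birkhoff's theorem, $f^*\circ S^n/n$ converges almost surely to $\int(f^*\circ S-f^*)\in[-\infty,A]$. It also converges to $0$ in probability. So $f^*\circ S-f^*$ is integrable with mean zero, and Birkhoff's theorem applies in both directions of time.
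\end{proof}

\subsection{Measures of positive entropy}

\begin{proof}[Proof of Proposition~\ref{tempered}(a)]
Condition $\nu$ on the past $(x_j)_{j\le0}$. The conditional measure of the cylinder $[x_1\cdots x_n]$ decays at the exponential rate $h(\nu)>0$, so the conditional measures have no atoms. The past and the number $\varphi_1(x)$ determine $\Pi(x)$, and hence they determine a proper sequence $x$. So the conditional law of $\varphi_1$ has no atoms. Consequently, for almost every $x$, the number $t_0=\varphi_1(x)$ is accumulated from both sides by values $\varphi_1(y)$, where $y\in X_r$ has the same past as $x$. Fix such an $x$ which is typical for the backward Birkhoff averages of $\log\ell_0$ and $\log\cos\varphi_0$.

Let $\varphi_j(t)$ solve \eqref{eq} for $j\le0$ with $\varphi_1=t$. Then $|\dot\varphi_j|\le\rho^{1-j}$, while $k_j(x)$ decays at most subexponentially as $j\to-\infty$. So there is an open interval $U\ni t_0$ on which $k_j(t)\ge k_j(x)/2$ for all $j\le1$.

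For $t\in U$, the Jacobi field of this family is nonzero and satisfies $\xi_j\to0$ as $j\to-\infty$. If $\xi_j\omega_{j-1}\le0$ for some $j$, then \eqref{jacobi} would make $|\xi_i|$ increase as $i$ decreases from $j$. Hence all $\xi_j$ and $\omega_j$ have one sign, and $0<B_j\le1/\tau_*$. It follows that
\[
\xi_{j+1}/\xi_j\le C\ell_j/\cos\varphi_j(x),
\]
and $|\xi_1|\asymp k_1$ by \eqref{end}. Thus there is $A$ such that, for all large $n$,
\begin{equation}\label{xi}
|\xi_{-n}(t)|\ge e^{-An}\qquad(t\in U).
\end{equation}

Choose $y^\pm\in X_r$ with the same past as $x$, such that $t^\pm=\varphi_1(y^\pm)$ lie in $U$ and $t^-<t_0<t^+$. Let $n$ be large. Suppose that $g_*(\sigma^{-n}x)\le\tau_*/4$, and that this clearance is attained at the center $o$.

As $t$ varies in $U$, the flight with index $-n$ moves by at most $C\rho^n$. Its endpoints are at distance at least $r+\tau_*$ from $o$. So $o$ projects onto its interior throughout, and $d_{-n}(o)$ keeps its sign. By \eqref{ddot} and \eqref{xi}, $|d_{-n}(o)|$ is monotone in $t$, with derivative at least $e^{-An}$ in absolute value. It is at least $r$ at both $t^-$ and $t^+$. Therefore
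\[
g_*(\sigma^{-n}x)\ge e^{-An}\min|t^\pm-t_0| .
\]
Lemma~\ref{tanny} now shows that $\nu$ is tempered.
\end{proof}

\subsection{Dependence on the radius}
Let $Y$ be the set of sequences which are proper elements of $X_r$ for some $r\in[r_0,r_1]$. Fix a positive $\varepsilon_0<\min\{\tau_*/2,\ \tau_*^2/(4r_1)\}$.

Call a center $o\ne o_0,o_1$ \emph{critical} for the letter $(o_0,o_1)$ if, for some $r\in[r_0,r_1]$ and some proper sequence in $X_r$ with this letter at time $0$, it lies within distance $r+\varepsilon_0$ of the $0$-th flight. A letter of length $\ell$ has at most $C\ell$ critical centers. We discuss those lying on the left of the flight. The others are handled by reflecting $\mathcal Z$.

Write $o-o_0=\kappa e_0+\zeta e_0^\perp/\ell_0$. For any $x\in X$ with this letter at time $0$, formula \eqref{dist} gives
\begin{equation}\label{F}
\begin{gathered}
F_{x,o}(r):=d_0(o)-r=\zeta\cos\eta_0-H(r),\\
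H(r)=r\big((1-\kappa)s_0+\kappa s_1\big).
\end{gathered}
\end{equation}
We claim that
\begin{equation}\label{kappa}
0<\kappa<1,\qquad 0<\zeta\le C .
\end{equation}
To see this, use the radius and the sequence which make $o$ critical. The center projects onto the flight at a distance $s\ge\tau_*/2$ from $q_0$, and $d=d_0(o)\in[r,r+\varepsilon_0]$. Hence
\[
\langle o-o_0,e_0\rangle=(k_0+s)L_0+(d-b_0)(b_1-b_0)\ge\Big(k_0^2+\frac{\tau_*^2}2\Big)-(k_0^2+2r\varepsilon_0)>0 .
\]
So $\kappa>0$, and symmetrically $\kappa<1$. The bounds on $\zeta$ follow from \eqref{F}, because $s_0,s_1>0$ and $\cos\eta_0\ge c$.

\begin{lemma}\label{nondeg}
There is an integer $N$ such that for all $x\in Y$, all $o$ critical for $x_0$, and all $\varepsilon>0$, the set $\{r\in[r_0,r_1]\colon|F_{x,o}(r)|\le\varepsilon\}$ is covered by $N$ intervals of length $C(\varepsilon\ell_0^2)^{1/N}$.
\end{lemma}

\begin{proof}
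Write $F=F_{x,o}$, and let $\|\cdot\|$ be the supremum norm on $\mathcal D$. It suffices to prove
\begin{equation}\label{doubling}
\max_{[0,r_1]}|F|\ge c\max\{\|F\|,\ \ell_0^{-2}\}.
\end{equation}
Indeed, the functions $F/\|F\|$ then form a normal family whose limits are all nonzero. By Hurwitz's theorem there is a uniform bound $N$ for the number of zeros $z_i$ of $F$ in a fixed smaller neighborhood of $[0,r_1]$, and $|F(r)|\ge c\|F\|\prod_i|r-z_i|$ on $[0,r_1]$. The lemma follows from this.

Suppose $\ell_0\le K$. There are only finitely many pairs of such a letter and a critical center. So $F(0)=\zeta\ge c$, while $\|F\|\le C$. This proves \eqref{doubling}.

Now suppose $\ell_0>K$. We first show that
\begin{equation}\label{jet}
\|u_0\|\le C\big(|u_0(0)|+|u_0'(0)|\big),
\end{equation}
where $u_0(0)=\chi_0/2$. Equation \eqref{equ} holds throughout $\mathcal D$. Each of its arcsines is a function of $(u_j,u_{j\pm1})$ which vanishes at $(0,0)$, and $|s_i|\le C|u_i|^2$. By Lemma~\ref{contraction}(b), the arcsine belonging to a letter of length $\ell$ is bounded in modulus by each of
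\[
C/\ell,\qquad \rho'\max\{|u_j|,|u_{j\pm1}|\},\qquad \rho'|u_j|+C|u_{j\pm1}|^2 .
\]
Lemma~\ref{long}(c) gives $1/\ell_0\le C\chi_0$. If $\ell_{-1}>K$, it also gives $1/\ell_{-1}\le C\chi_0$. Then the first bound yields $\|u_0\|\le C\chi_0$, and \eqref{jet} holds.

Let $\ell_{-1}\le K$. Lemma~\ref{long}(c) gives $1/\ell_{-2}\le C\chi_{-1}$, whether or not $\ell_{-2}>K$. Applying the first two bounds at $j=0$ and $j=-1$, we get
\[
2\max\{|u_0|,|u_{-1}|\}\le C(\chi_0+\chi_{-1})+\rho'\max\{|u_0|,|u_{-1}|\}.
\]
So $\|u_{-1}\|\le C(\chi_0+\chi_{-1})$. The third bound at $j=0$ then gives
\[
\|u_0\|\le C(\chi_0+\chi_{-1}^2).
\]
On the other hand, differentiating \eqref{equ} at $r=0$ gives
\[
2u_0'(0)=\frac{s_0(0)-s_1(0)}{\ell_0}+\frac{s_0(0)-s_{-1}(0)}{\ell_{-1}}.
\]
Here $s_j(0)=1-\cos(\chi_j/2)\asymp\chi_j^2$. Hence $\chi_{-1}^2\le C(|u_0'(0)|+\chi_0)$, and \eqref{jet} follows.

By \eqref{jet} and Montel's theorem, $\max_{[r_0,r_1]}|u_0|\ge c\|u_0\|$. Also $\|u_0\|\ge\chi_0/2\ge c/\ell_0$. By symmetry, both statements hold for $u_1$. For real $r$ we have $u_j\in(-\pi/2,3\pi/2)$, so $s_j\ge cu_j^2$. By \eqref{kappa} the two terms of $H$ are nonnegative on $[r_0,r_1]$. Therefore
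\[
\max_{[r_0,r_1]}H\ge c\big((1-\kappa)\|u_0\|^2+\kappa\|u_1\|^2\big)\ge c\max\{\|H\|,\ \ell_0^{-2}\}.
\]
Finally, $\max_{[0,r_1]}|F|$ is at least $F(0)=\zeta$ and at least $\max_{[r_0,r_1]}H-\zeta$, while $\|F\|\le C\zeta+\|H\|$. This proves \eqref{doubling}.
\end{proof}

\subsection{Measures of zero entropy}
We need a notion of low complexity which does not depend on the measure.

\begin{lemma}\label{universal}
There is a function $P$ on finite words, whose restriction to each $\mathbb A^n$ is a probability vector, with the following property. If $\nu$ is ergodic on $X$, $\log\ell_0$ is integrable and $h(\nu)=0$, then almost surely $(1/n)\log P(x_0\cdots x_{n-1})\to0$.
\end{lemma}

\begin{proof}
Let $p_*$ be the probability vector on $\mathbb A$ proportional to $|e|^{-3}$. Consider triples $(k,f,\varepsilon)$, where $k\ge1$, the map $f\colon\mathbb A^k\to\mathbb A$ is constant outside a finite set, and $\varepsilon\in(0,1)$ is rational. There are countably many. Let $P_i$ be the law of the following process attached to the $i$-th triple. The first $k$ letters are drawn from $p_*$. Each later letter is, with probability $1-\varepsilon$, the value of $f$ on the preceding $k$ letters, and is otherwise drawn from $p_*$. Put $P=\sum_{i\ge1}2^{-i}P_i$.

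By Birkhoff's theorem, almost surely
\[
\limsup_{n\to\infty}-\frac1n\log P_i(x_0\cdots x_{n-1})\le-\log(1-\varepsilon)+\int_{D}\log\frac1{\varepsilon p_*(x_0)}\,d\nu,
\]
where $D=\{x_0\ne f(x_{-k}\cdots x_{-1})\}$. Since $h(\nu)=0$, the letter $x_0$ is measurable with respect to the earlier ones. So for each $\varepsilon$ we can choose $k$ and $f$ to make $\nu(D)$, and hence the integral, arbitrarily small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tempered}(b)]
It suffices to treat $\mathcal E\cap[r_0,r_1]$. Fix a small $\varepsilon>0$. Let $W_n$ be the set of words $w=w_{-n}\cdots w_n$ which occur in $Y$ and satisfy $P(w)\ge e^{-\varepsilon n}$ and $|w_0|\le e^{\varepsilon n}$. Then $\#W_n\le e^{\varepsilon n}$. For each $w\in W_n$, choose $y^w\in Y$ which reads $w$ on $[-n,n]$.

By \eqref{holder}, \eqref{F} and \eqref{kappa}, there is $C_1$ such that $|F_{x,o}-F_{y^w,o}|\le C_1\rho^n$ on $[r_0,r_1]$ whenever $x$ reads $w$ on $[-n,n]$. Let $\mathcal E_n$ be the set of $r\in[r_0,r_1]$ such that
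\[
|F_{y^w,o}(r)|\le(C_1+1)\rho^n
\]
for some $w\in W_n$ and some $o$ critical for $w_0$, on either side. By Lemma~\ref{nondeg}, $\mathcal E_n$ is covered by $Ce^{2\varepsilon n}$ intervals of length $C(e^{2\varepsilon}\rho)^{n/N}$. Hence
\[
\dim_H\limsup_{n\to\infty}\mathcal E_n\le\frac{2\varepsilon N}{\log(1/\rho)-2\varepsilon}.
\]

Let $r\in\mathcal E\cap[r_0,r_1]$, and let $\nu$ be a measure as in the definition of $\mathcal E$. By (a), $h(\nu)=0$. By Lemma~\ref{tanny}, almost every $x$ satisfies $g_*(\sigma^nx)\le\rho^n$ for infinitely many $n$. By Lemma~\ref{universal} and the integrability of $\log\ell_0$, the word $x_0\cdots x_{2n}$ belongs to $W_n$ for all large $n$. Therefore $r\in\mathcal E_n$ for infinitely many $n$. Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\section{Proofs of the main results}

We first work on $\mathcal M(X_r)$. Put $\hat I(\nu)=\lambda(\nu)-h(\nu)$ if $\nu$ is invariant and $\lambda(\nu)<\infty$, and $\hat I(\nu)=\infty$ otherwise. Using Lemma~\ref{coding}, we regard $m$ as a measure on $X_r^\circ$ and $E_n$ as a subset of $X_r^\circ$. Let $\hat m_n$ be the law of $V_n$ under $m$, and define the unnormalized measure
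\[
\hat\mu_n=\sum_{x\in E_n}e^{S_n\Phi(x)}\delta_{V_n(x)}.
\]
In Sections~4.1--4.3 the radius is arbitrary.

\subsection{Connecting orbits}
For $\delta>0$, consider the closed set
\[
\Gamma_\delta=\{x\in X\colon g(\sigma^jx)\ge\delta\rho^{|j|/2}\text{ for all }j\}.
\]
A tempered measure is carried by $\bigcup_\delta\Gamma_\delta$.

We use two standard facts, valid for finite and infinite horizon. They are the growth lemma and the equidistribution of standard pairs \cite[Chapters~5 and~7]{CM06}. Let $W$ be a short arc of an unstable manifold, contained in one homogeneity strip, and let $m_W$ be its normalized length.
\begin{itemize}
\item[(i)] For all $\varepsilon>0$ and all large $n$, the set of $y\in W$ such that $T^ny$ lies within $\varepsilon$ of an endpoint of its smooth component of $T^nW$ has $m_W$-measure at most $C'\varepsilon$. Here $C'$ depends only on the table.
\item[(ii)] $T^n_*m_W\to m$ weakly.
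\end{itemize}
The same statements hold for stable manifolds and $T^{-1}$.

\begin{lemma}\label{connect}
Let $x,y\in\Gamma_\delta$ and $R\ge1$. For every large $N$ there is $z\in X_r^\circ$ such that $z_j=x_j$ for $j\le R$ and $z_{N+j}=y_j$ for $j\ge-R$.
\end{lemma}

\begin{proof}
Solve \eqref{eq} for $x$ at the indices $j\le R$, with $\varphi_{R+1}=t$ near $\varphi_{R+1}(x)$. The clearance of the $j$-th flight changes by at most $C\rho^{R-j}|t-\varphi_{R+1}(x)|$, so all these clearances stay positive. The points $(q_0,v_0)$ therefore form an arc $W$ of an unstable manifold, whose trajectories follow the letters $x_j$, $j\le R$, without tangency. Likewise $y$ gives an arc $W'$ of a stable manifold. We shorten both arcs so that (i) and (ii) apply.

Call a point of $T^nW$ or $T^{-n'}W'$ \emph{central} if it is at distance more than $\varepsilon$ from the ends of its component. By (i), we can fix $\varepsilon$ so that the central points have mass greater than $3/4$ for all large $n$ and $n'$. Partition $M$ into finitely many rectangles of diameter much smaller than $\varepsilon$. By (ii), for large $n$ the rectangles containing a central point of $T^nW$ have total Liouville measure greater than $2/3$. The same holds for $T^{-n'}W'$. So some rectangle contains central points of both.

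Stable and unstable curves are graphs over $\theta$, with slopes of opposite signs bounded away from $0$ and $\infty$. Hence the two components cross. The trajectory through the crossing point is regular, and its itinerary is the required $z$, with $N=n+n'$.
\end{proof}

\subsection{Lower bound}

\begin{prop}\label{lower}
Let $\hat I(\nu)<\infty$, and suppose that almost every ergodic component of $\nu$ is tempered. Then for every neighborhood $\mathcal G$ of $\nu$,
\[
\liminf_{n\to\infty}\frac1n\log\hat m_n(\mathcal G)\ge-\hat I(\nu),\qquad
\liminf_{n\to\infty}\frac1n\log\hat\mu_n(\mathcal G)\ge-\hat I(\nu).
\]
\end{prop}

\begin{proof}
We may assume that $\mathcal G$ is defined by approximate values on finitely many cylinders $A$. Let $\varepsilon>0$ be small. Constants in $O(\varepsilon)$ depend only on $\nu$.

Entropy is affine under the ergodic decomposition. So there are tempered measures $\nu_1,\dots,\nu_Q$ such that the means of $h(\nu_i)$, $\lambda(\nu_i)$ and $\nu_i(A)$ are within $\varepsilon$ of $h(\nu)$, $\lambda(\nu)$ and $\nu(A)$. Choose $\delta$ with $\nu_i(\Gamma_\delta)>0$ for all $i$, and a point $x^i$ in the support of $\nu_i|_{\Gamma_\delta}$. Choose $R$ with $C_0\rho^R\le\delta/4$.

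\smallskip
\noindent\emph{Connecting words.}
Fix a large $N>R$. Lemma~\ref{connect} gives sequences $z^i$ leading from $x^i$ to $x^{i+1}$ in $N$ steps, where $x^{Q+1}=x^1$. It gives one more sequence, leading from $x^Q$ to $x^1$ in $N+1$ steps. The letters of each such sequence at the times $0,\dots,N-1$, respectively $0,\dots,N$, form a \emph{connecting word}. Let $\delta'>0$ be the least clearance of these sequences at those times. Choose $R'\ge R$ with $C_0\rho^{R'}\le\delta'/2$. The set
\[
G_i=\{x\in\Gamma_\delta\colon x_j=x^i_j\text{ for }|j|\le R'\}
\]
has positive $\nu_i$-measure.

\smallskip
\noindent\emph{Blocks.}
By the ergodic theorem, for every large $L$ there is $n_i\in[L,(1+\varepsilon)L]$ with $\nu_i(G_i\cap\sigma^{-n_i}G_i)\ge\nu_i(G_i)^2/2$. By the theorems of Birkhoff and Shannon--McMillan--Breiman, we obtain a finite set of at least $e^{(h(\nu_i)-\varepsilon)n_i}$ words of length $n_i$, called \emph{blocks of type $i$}. Each block $w$ is the initial word of a point $x^w\in G_i\cap\sigma^{-n_i}G_i$ with
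\[
S_{n_i}\Phi(x^w)\ge-(\lambda(\nu_i)+\varepsilon)n_i,\qquad |V_{n_i}(x^w)(A)-\nu_i(A)|<\varepsilon .
\]
A \emph{loop} consists of blocks of types $1,\dots,Q$ in this order, each followed by a connecting word leading to the next type. Loops have length $n^*=\sum_in_i+QN$ or $n^*+1$.

\smallskip
\noindent\emph{Concatenation.}
Let $z\in X$ be any bi-infinite concatenation of loops. Around a connecting word, $z$ agrees with the corresponding connecting sequence for a further $R'$ steps in both directions. By \eqref{holder}, the clearances of $z$ there are at least $\delta'/2$. So $\Phi$ is bounded there, independently of $L$.

Around a block $w$, the sequence $z$ agrees with $x^w$ for a further $R$ steps in both directions. At position $j$ of the block, put $d=\min\{j,n_i-j\}$. The clearance of $x^w$ is at least $\delta\rho^{d/2}$. By \eqref{holder}, the clearance, the angle and the flight length of $z$ differ from those of $x^w$ by at most $\delta\rho^d/4$. So $z\in X_r^\circ$, and its clearances have a positive lower bound independent of $z$. The relative errors in $k_j$ and $\tau_j$ are at most $C\rho^{d/2}$. By Lemma~\ref{volume}(a), the sum of $\Phi$ along the block differs from $S_{n_i}\Phi(x^w)$ by at most $C$.

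Now fix $L$ large. Every large $n$ is a sum of terms $n^*$ and $n^*+1$. Fixing one such decomposition and choosing the blocks freely, we obtain at least $e^{(h(\nu)-O(\varepsilon))n}$ points $z\in E_n$. Each satisfies
\[
S_n\Phi(z)\ge-(\lambda(\nu)+O(\varepsilon))n,
\]
and $V_n(y)\in\mathcal G$ for every $y\in X_r$ beginning with $z_0\cdots z_{n-1}$. This proves the bound for $\hat\mu_n$.

Finally, move the boundary values $(\varphi_0,\varphi_n)$ of such a point $z$ within a small square, whose size is independent of $n$ and $z$. By Lemma~\ref{contraction}(a) and the uniform clearance, all $n$ flights keep positive clearance, and the relative errors in $k_j$ and $\tau_j$ have a bounded sum. Lemma~\ref{volume} gives
\[
m[z_0\cdots z_{n-1}]\ge c'e^{S_n\Phi(z)}
\]
with $c'>0$ independent of $n$ and $z$. These cylinders are disjoint, and the bound for $\hat m_n$ follows.
\end{proof}

\subsection{Upper bound}

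\begin{prop}\label{upper}
The function $\hat I$ has compact sublevel sets. For every closed $\mathcal C\subset\mathcal M(X_r)$,
\[
\limsup_{n\to\infty}\frac1n\log\max\{\hat m_n(\mathcal C),\hat\mu_n(\mathcal C)\}\le-\inf_{\mathcal C}\hat I .
\]
\end{prop}

\begin{proof}
By Lemma~\ref{long}, there is a probability vector $p$ on $\mathbb A$ proportional to $|e|^{-5/4}$ on $\mathbb A'$ and to $|e|^{-3}$ elsewhere. Define $\Psi$ on $\mathbb A^{\mathbb Z}$ by $\Psi(x)=\Phi(x)-\log p(x_0)$ on $X_r$, and $\Psi=-\infty$ elsewhere. It is upper semicontinuous. By \eqref{size} and Lemma~\ref{long}(a),
\begin{equation}\label{Psi}
\Psi\le C-\tfrac14\log\ell_0 .
\end{equation}

Let $\bar w$ denote the periodic repetition of a word $w\in\mathbb A^n$. We use the process-level LDP of Donsker and Varadhan for independent variables \cite[Chapter~6]{RS15}. It states that when $w$ has law $p^{\otimes n}$, the measures $V_n(\bar w)$ satisfy the LDP on $\mathcal M(\mathbb A^{\mathbb Z})$ with a good rate function $\mathcal H$. This function is infinite at non-invariant measures, and
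\[
\mathcal H(\nu)=-\int\log p(x_0)\,d\nu-h(\nu)
\]
for invariant $\nu$ whenever the integral is finite.

For invariant $\nu$, by \eqref{Psi}, we have $\int\Psi\,d\nu>-\infty$ if and only if $\nu(X_r)=1$ and $\lambda(\nu)<\infty$. Thus
\[
\hat I(\nu)=\mathcal H(\nu)-\int\Psi\,d\nu .
\]
In particular $\hat I$ is lower semicontinuous and has compact sublevel sets.

By Lemma~\ref{volume}, both $\hat m_n(\mathcal C)$ and $\hat\mu_n(\mathcal C)$ are at most
\begin{equation}\label{sum}
C\sum_{w\in\mathbb A^n}p^{\otimes n}(w)\sup\{e^{S_n\Psi(x)}\colon x\in X_r\cap[w],\ V_n(x)\in\mathcal C\},
\end{equation}
where the supremum of the empty set is $0$. Let $\Psi_k(y)$ be the larger of $-k$ and the supremum of $\Psi$ over the sequences which agree with $y$ on $[-k,k]$. These functions are bounded and continuous, and they decrease to $\Psi$. Let $\mathcal C_k$ be the closed $1/k$-neighborhood of $\mathcal C$ in the Prokhorov metric.

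For $x$ as in \eqref{sum}, we have $S_n\Psi(x)\le S_n\Psi_k(\bar w)+O_k(1)$. Also $V_n(\bar w)\in\mathcal C_k$ once $n$ is large in terms of $k$. By Varadhan's lemma \cite[Section~4.3]{DZ98}, the exponential growth rate of \eqref{sum} is at most
\[
\sup_{\nu\in\mathcal C_k}\Big(\int\Psi_k\,d\nu-\mathcal H(\nu)\Big).
\]
The functions being maximized have compact superlevel sets and decrease to $-\hat I$, and the sets $\mathcal C_k$ decrease to $\mathcal C$. Hence these suprema decrease to $-\inf_{\mathcal C}\hat I$.
\end{proof}

\subsection{Proof of Theorem B}
We first check that $\hat I\ge0$. For ergodic measures of zero entropy this is clear. For those of positive entropy it follows from Propositions~\ref{tempered}(a) and~\ref{lower}, since $\hat m_n$ is a probability measure. The general case follows by ergodic decomposition.

Proposition~\ref{upper}, applied to $\hat m_n$ and the whole space, shows that $\inf\hat I=0$. The infimum is attained. Let $\nu$ be any minimizer. Almost every ergodic component of $\nu$ satisfies $h=\lambda>0$, and so is tempered. Thus Proposition~\ref{lower} applies to $\nu$. Together with Proposition~\ref{upper}, it gives $(1/n)\log Z_n\to0$.

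The map $T$ is modeled by a Young tower with exponential tails \cite{You98,Che99}. Hence, for Lipschitz $f\colon M\to\mathbb R$ and $\varepsilon>0$, the Liouville measure of $\{|S_nf/n-\int f\,dm|>\varepsilon\}$ decays exponentially \cite{MN08,CG12}. If $\Pi_*\nu\neq m$, then Proposition~\ref{lower} would contradict this for a suitable $f$ and $\varepsilon$. So every minimizer projects to $m$.

For an open neighborhood $\mathcal G$ of $m$, the set $\{\nu\colon\Pi_*\nu\notin\mathcal G\}$ is closed and contains no minimizer. The infimum of $\hat I$ on it is therefore positive. Proposition~\ref{upper} gives the exponential decay, and the last assertion of Theorem~B follows. \qed

\subsection{Proofs of Theorem A and the Corollary}
Let $\mathcal E$ be as in Proposition~\ref{tempered}(b), and let $r\notin\mathcal E$. If $\hat I(\nu)<\infty$, then almost every ergodic component of $\nu$ has finite exponent, and hence is tempered. By Propositions~\ref{lower} and~\ref{upper} and Theorem~B, both $\hat m_n$ and $\hat\mu_n/Z_n$ satisfy the LDP on $\mathcal M(X_r)$ with the good rate function $\hat I$.

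We apply the contraction principle \cite[Section~4.2]{DZ98} to the continuous map $\Pi_*$. Every measure with $\hat I<\infty$ is carried by $X_r^\circ$, where $\Pi$ is a conjugacy onto the regular points. So the resulting rate function on $\mathcal M(M)$ is $I$. This proves Theorem~A.

Part (a) of the Corollary follows from the contraction principle and Varadhan's lemma. If the horizon is finite, then $e_0$ is a bounded continuous function on $X_r$, and the displacement is $S_ne_0+O(1)$. So (b) follows by contraction from the LDP on $\mathcal M(X_r)$. \qed

\subsection{Some open questions}
We do not know whether the LDP can fail for $r\in\mathcal E$, and our argument does not exhibit a particular radius outside $\mathcal E$. Propositions~\ref{tempered}(a), \ref{lower} and~\ref{upper} show that any failure must be caused by ergodic measures of zero entropy. That the scatterers are equal discs is used most heavily in the continuation to $r=0$ and in Lemma~\ref{nondeg}. An extension to typical convex scatterers would need a substitute for that lemma.

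\begin{thebibliography}{99}

\bibitem{BD20} V. Baladi and M. F. Demers, On the measure of maximal entropy for finite horizon Sinai billiard maps, J. Amer. Math. Soc. 33 (2020).

\bibitem{BD22} V. Baladi and M. F. Demers, Thermodynamic formalism for dispersing billiards, J. Mod. Dyn. 18 (2022).

\bibitem{CG12} J.-R. Chazottes and S. Gou\"ezel, Optimal concentration inequalities for dynamical systems, Comm. Math. Phys. 316 (2012).

\bibitem{Chen04} Y.-C. Chen, Anti-integrability in scattering billiards, Dyn. Syst. 19 (2004).

\bibitem{Che99} N. Chernov, Decay of correlations and dispersing billiards, J. Stat. Phys. 94 (1999).

\bibitem{CM06} N. Chernov and R. Markarian, \emph{Chaotic billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem{CRT19} Y. M. Chung, J. Rivera-Letelier and H. Takahasi, Large deviation principle in one-dimensional dynamics, Invent. Math. 218 (2019).

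\bibitem{CDLZ24} V. Climenhaga, M. F. Demers, Y. Lima and H.-K. Zhang, Lyapunov exponents and nonadapted measures for dispersing billiards, Comm. Math. Phys. 405 (2024).

\bibitem{CGS92} P. Cvitanovi\'c, P. Gaspard and T. Schreiber, Investigation of the Lorentz gas in terms of periodic orbits, Chaos 2 (1992).

\bibitem{DZ98} A. Dembo and O. Zeitouni, \emph{Large deviations techniques and applications}, 2nd ed., Springer, 1998.

\bibitem{DZ11} M. F. Demers and H.-K. Zhang, Spectral analysis of the transfer operator for the Lorentz gas, J. Mod. Dyn. 5 (2011).

\bibitem{IJV26} G. Iommi, T. Jordan and A. Velozo, Pressure at infinity and large deviations, arXiv:2609.16220.

\bibitem{IRV26} G. Iommi, F. Riquelme and A. Velozo, Equidistribution and thermodynamics at infinity, arXiv:2608.19457.

\bibitem{Kat80} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, Publ. Math. IH\'ES 51 (1980).

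\bibitem{Kif90} Y. Kifer, Large deviations in dynamical systems and stochastic processes, Trans. Amer. Math. Soc. 321 (1990).

\bibitem{LM18} Y. Lima and C. Matheus, Symbolic dynamics for non-uniformly hyperbolic surface maps with discontinuities, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem{MN08} I. Melbourne and M. Nicol, Large deviations for nonuniformly hyperbolic systems, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{RS15} F. Rassoul-Agha and T. Sepp\"al\"ainen, \emph{A course on large deviations with an introduction to Gibbs measures}, Grad. Stud. Math. 162, Amer. Math. Soc., 2015.

\bibitem{RY08} L. Rey-Bellet and L.-S. Young, Large deviations in non-uniformly hyperbolic dynamical systems, Ergodic Theory Dynam. Systems 28 (2008).

\bibitem{Tak} H. Takahasi, Level-2 large deviation principle for countable Markov shifts without Gibbs states, arXiv preprint (2023).

\bibitem{Tan74} D. Tanny, A zero-one law for stationary sequences, Z. Wahrscheinlichkeitstheorie verw. Gebiete 30 (1974).

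\bibitem{Taz23} R. Tazume, Density of periodic measures for piecewise monotonic maps, arXiv:2311.03856.

\bibitem{You90} L.-S. Young, Some large deviation results for dynamical systems, Trans. Amer. Math. Soc. 318 (1990).

\bibitem{You98} L.-S. Young, Statistical properties of dynamical systems with some hyperbolicity, Ann. of Math. 147 (1998).

\end{thebibliography}

\end{document}
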